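\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\length}{\operatorname{length}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\fillarea}{\operatorname{FillArea}}
\newcommand{\fillrad}{\operatorname{FillRad}}

\begin{document}

\title[A flat plane theorem]{A flat plane theorem for groups with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group with quadratic Dehn function is either Gromov hyperbolic or contains quasi-isometric copies of subsets of $\Z^2$ of density arbitrarily close to one. The corresponding statement holds in every rank for cocompact spaces with Euclidean isoperimetric inequalities. In particular, the asymptotic rank of such a space is realized by one normed space which embeds isometrically in every asymptotic cone. We also determine the optimal constant in Wenger's filling radius criterion for hyperbolicity.
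\end{abstract}

\maketitle

\section{Introduction}

The flat plane theorem of Eberlein and Gromov asserts that a proper cocompact ${\rm CAT}(0)$-space is either Gromov hyperbolic or contains an isometric copy of the Euclidean plane, see \cite[III.H.1.5]{BH}. Its proof rests on convexity of the distance function. The main purpose of this article is to show that a quadratic isoperimetric inequality alone produces a plane, provided one allows holes of arbitrarily small density.

\begin{thm}\label{thm:groups}
Let $G$ be a finitely presented group with at most quadratic Dehn function, endowed with a word metric $d$. If $G$ is not Gromov hyperbolic then there is a norm $\|\cdot\|$ on $\R^2$ with the following property. For every $\varepsilon>0$ there exist a set $\Lambda\subset\Z^2$ of density greater than $1-\varepsilon$ and a quasi-isometric embedding $f:\Lambda\to G$ such that
\[
 d(f(x),f(y))=\|x-y\|+o(\|x-y\|)
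\]
as $\|x-y\|\to\infty$, uniformly in $x,y\in\Lambda$.
\end{thm}

The density of $\Lambda\subset\Z^k$ is the limit of $\#(\Lambda\cap[-R,R]^k)/(2R+1)^k$ as $R\to\infty$. A hyperbolic group contains no such sets, so the theorem characterizes hyperbolicity among groups with at most quadratic Dehn function. It applies, for example, to all automatic groups. The exponent two cannot be replaced by three: the asymptotic cone of the Heisenberg group contains no normed plane, and so by Theorem~\ref{thm:main} below and its proof the conclusion fails for this group. Nor can one hope for a subgroup $\Z^2$, since Martelli \cite{Mar} has constructed a non-hyperbolic ${\rm CAT}(0)$ group without one.

The closest earlier result in this generality is due to Wenger \cite{W08}. On the way to his sharp isoperimetric criterion for hyperbolicity he proved that, under a quadratic isoperimetric inequality, a non-hyperbolic space contains almost isometric copies of all finite subsets of some normed plane. Each finite set appears at its own large scale, and the copies are unrelated. Theorem~\ref{thm:groups} provides a single map which is controlled at all scales, down to a bounded one.

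Theorem~\ref{thm:groups} is a special case of a result valid in every rank. The terms in its statement are explained in Section~\ref{sec:prelim}. An \emph{almost-flat} is a map $\Z^k\to X$ which behaves as in Theorem~\ref{thm:groups} on sets of density arbitrarily close to one.

\begin{thm}\label{thm:main}
Let $k\geq2$ and let $X$ be a proper cocompact geodesic metric space which admits Euclidean isoperimetric inequalities up to dimension $k$. Then the following are equivalent.
\begin{enumerate}
\item The asymptotic rank of $X$ is at least $k$.
\item $X$ contains a $k$-dimensional almost-flat.
\item There are a $k$-dimensional normed space $V$ and a map $F:V\to X$ with
\[
 d(F(x),F(y))=\|x-y\|+o(\|x\|+\|y\|)\quad\text{as }\|x\|+\|y\|\to\infty .
\]
\item There is a $k$-dimensional normed space which embeds isometrically in every asymptotic cone of $X$.
\end{enumerate}
If $k=2$ these conditions hold if and only if $X$ is not Gromov hyperbolic.
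\end{thm}

Maps as in (3) are sublinearly biLipschitz embeddings in the sense of Cornulier \cite{Cor}. Under convexity assumptions one obtains genuine flats from (1). This was shown by Kleiner \cite{Kle} for Busemann spaces, extending work of Anderson and Schroeder \cite{AS}, and by Descombes \cite{Des} for spaces with conical bicombings. See also \cite{DL}, and \cite{Pap} for quasi-flats in semihyperbolic groups. Theorem~\ref{thm:main} assumes neither convexity nor a combing. We do not know whether the holes can be removed, that is, whether $X$ must contain a quasi-isometric copy of $\R^k$.

As a consequence, in cocompact spaces the sharp constants for hyperbolicity can be read off along any sequence of scales.

\begin{cor}\label{cor:scales}
Let $X$ be as in Theorem~\ref{thm:main} with $k=2$, and not Gromov hyperbolic. Let $\eta>0$. Then for every sufficiently large $L$ there are loops $\gamma,\gamma'$ in $X$ of length at most $L$ with
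\[
 \fillarea_{L^\infty(X)}(\gamma)\geq\Big(\frac1{4\pi}-\eta\Big)L^2,
 \qquad
 \fillrad_{L^\infty(X)}(\gamma')\geq\Big(\frac18-\eta\Big)L .
\]
\end{cor}

The constant $\frac1{4\pi}$ is that of \cite{W08}. The optimal constant $\alpha_0$ for the filling radius was left undetermined there, with the bounds $\frac3{32}\leq\alpha_0\leq\frac18$. For the intrinsic filling radius in arbitrary geodesic spaces Papasoglu obtained the constant $\frac1{73}$, and the conjectured optimal value is $\frac18$, see \cite[Section 6]{W08}. Our last result needs no group action.

\begin{thm}\label{thm:radius}
We have $\alpha_0=\frac18$. A geodesic metric space $X$ is Gromov hyperbolic in each of the following cases.
\begin{enumerate}
\item $X$ is admissible and, for some $\varepsilon>0$, every sufficiently long Lipschitz loop satisfies $\fillrad_{L^\infty(X)}(\gamma)\leq\frac{1-\varepsilon}8\length(\gamma)$.
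\item Every sufficiently long Lipschitz loop satisfies $\fillrad_X(\gamma)\leq\frac1{10}\length(\gamma)$.
\end{enumerate}
\end{thm}

Part (1) confirms the conjecture for admissible spaces. We do not settle it for arbitrary geodesic spaces, where the optimal constant is now known to lie between $\frac1{10}$ and $\frac18$.

\subsection{Outline of the main argument}
The implication from (1) to (2) is proved in three steps.

{\it Step 1:} The isoperimetric inequalities yield large $k$-chains in $X$ and Lipschitz maps to $\R^k$ under which the chains cover a definite proportion of their own volume. We slice each chain over a lattice. The slices are $0$-chains of non-zero degree, and neighboring slices are at bounded distance on average. This is a discrete form of the $BV$ estimate for slices of currents in \cite{AK}.

{\it Step 2:} We look at the slices from a random lattice point and pass to a limit, as in Furstenberg's correspondence principle. In the limit each slice splits into finitely many clusters at infinite distance from each other, and the degree of each cluster is constant along $\Z^k$. A cluster of non-zero degree defines a stationary pseudometric on $\Z^k$ with integrable increments. It differs from the distance between actual points of $X$ by a stationary error.

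{\it Step 3:} The subadditive ergodic theorem produces a norm. The increments are not integrable enough for a uniform shape theorem, but the maximal inequality gives uniform convergence outside a set of small density. This is where the holes come from.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains definitions. Step 1 is carried out in Section~\ref{sec:chains}. Section~\ref{sec:ergodic} gives the ergodic theorem needed in Step 3. Step 2 and the proofs of Theorems~\ref{thm:groups} and~\ref{thm:main} are in Section~\ref{sec:main}. Corollary~\ref{cor:scales} and Theorem~\ref{thm:radius} are proved in Section~\ref{sec:radius}.

\section{Preliminaries}\label{sec:prelim}

We write $|x|$ for the maximum norm of $x\in\R^k$, and $e_1,\dots,e_k$ for the standard basis. Lipschitz constants of maps to $\R^k$ refer to this norm. By McShane's theorem, such maps extend from subsets with the same Lipschitz constant. A proper metric space is \emph{cocompact} if the translates of some compact set under its isometry group cover it.

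\subsection{Chains and isoperimetric inequalities}
For $s>0$ let $C^s_j(X)$ be the free abelian group generated by the tuples $\sigma=(\sigma_0,\dots,\sigma_j)$ of points of $X$ of diameter at most $s$, with the usual boundary operator. We write $S(\sigma)$ for the coefficients of a chain $S$ and set $|S|:=\sum_\sigma|S(\sigma)|$.

\begin{defn}
$X$ admits \emph{Euclidean isoperimetric inequalities up to dimension $k$} if for all $1\leq j\leq k-1$ and $s>0$ there are $s',C$ such that every cycle $z\in C^s_j(X)$ bounds some $S\in C_{j+1}^{s'}(X)$ with $|S|\leq C|z|^{1+1/j}$.
\end{defn}

For $k=2$ this is a coarse homological quadratic isoperimetric inequality. It holds for the Cayley graph of a finitely presented group with at most quadratic Dehn function. Indeed, a $1$-cycle is homologous, at linear cost, to a sum of edge loops of comparable total length, and each loop bounds a van Kampen diagram.

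A map $\Phi:X\to\R^k$ sends each tuple to an affine simplex, and so sends a chain $S$ to a polyhedral chain $\Phi_\#S$. If $S$ has dimension $k$ then $\Phi_\#S$ is given by an integer-valued multiplicity function $\theta$ on $\R^k$. We set
\[
 \mathcal V(S,\Phi):=\mathcal L^k(\{\theta\neq0\}).
\]

The \emph{degree} of a $0$-chain $T$ is the sum of its coefficients. If it is zero, we put
\[
 \|T\|:=\sup\Big\{\sum_xT(x)g(x):\ g\text{ is $1$-Lipschitz}\Big\}.
\]
If $T$ is written as a sum of signed unit point masses, then by Kantorovich duality $\|T\|$ is the least total distance in a pairing of the positive with the negative ones. The same applies in pseudometric spaces.

\subsection{Asymptotic rank and almost-flats}
An \emph{asymptotic subset} of $X$ is a compact Gromov--Hausdorff limit of spaces $(Z_n,r_n^{-1}d)$ with $Z_n\subset X$ and $r_n\to\infty$. Compact subsets of asymptotic cones are examples. The \emph{asymptotic rank} of $X$ is at least $k$ if some asymptotic subset contains a Lipschitz image, of positive $\mathcal H^k$-measure, of a compact subset of $\R^k$, see \cite{W11}. Kirchheim's metric differentiability theorem \cite{Kir}, in the form \cite[Theorem 2.1]{W08}, gives the following.

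\begin{lem}\label{lem:kirchheim}
If the asymptotic rank of $X$ is at least $k$ then there is a norm on $\R^k$ such that, for every finite $A\subset\R^k$ and every $\delta>0$, there are arbitrarily large $t$ and $(1+\delta)$-biLipschitz maps $(A,t\|\cdot\|)\to X$.
\end{lem}

A function $u:[0,\infty)\to[0,\infty)$ is called \emph{sublinear} if it is non-decreasing and $u(t)/t\to0$ as $t\to\infty$.

\begin{defn}\label{def:flat}
A map $f:\Z^k\to X$ is an \emph{almost-flat} if there are a norm $\|\cdot\|$ on $\R^k$, sets $\Lambda_1\subset\Lambda_2\subset\dots\subset\Z^k$ whose densities exist and tend to $1$, and sublinear functions $u_j$, such that
\[
 \big|d(f(x),f(y))-\|x-y\|\big|\leq u_j(|x-y|)\qquad\text{for all }x,y\in\Lambda_j .
\]
\end{defn}

In particular, each restriction $f|_{\Lambda_j}$ is a quasi-isometric embedding.

\section{Chains which cover their own volume}\label{sec:chains}

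We say that $X$ satisfies condition $(*_k)$ if there are $s,C>0$, chains $S_n\in C_k^s(X)$ and $1$-Lipschitz maps $\Phi_n:X\to\R^k$ such that the numbers $\mathcal V_n:=\mathcal V(S_n,\Phi_n)$ are positive and
\[
 |S_n|\leq C\,\mathcal V_n,\qquad |\partial S_n|/\mathcal V_n\to0 .
\]

\begin{prop}\label{prop:chains}
Let $X$ be a geodesic space with Euclidean isoperimetric inequalities up to dimension $k$. If the asymptotic rank of $X$ is at least $k$, or if $k=2$ and $X$ is not Gromov hyperbolic, then $X$ satisfies $(*_k)$.
\end{prop}

\begin{proof}
Suppose first that the asymptotic rank is at least $k$. By Lemma~\ref{lem:kirchheim} there is a constant $K$ such that, for every $m\in\N$, there are arbitrarily large $t\geq1$ and maps $\psi:\{0,\dots,m\}^k\to X$ with
\[
 t|x-y|\leq d(\psi(x),\psi(y))\leq Kt|x-y|.
\]
The constants $s$ and $C$ below are independent of $m$ and $t$.

Subdivide $Q:=[0,m]^k$ into unit cubes. We extend $\psi$ to a chain map $c$ from the cubical chains of $Q$ to $C^s_*(X)$ such that $|c(\sigma)|\leq Ct^j$ for each $j$-cube $\sigma$. For edges we subdivide geodesics. For higher cubes we fill $c(\partial\sigma)$, using the isoperimetric inequalities inductively. Then $S:=c(Q)$ satisfies
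\[
 |S|\leq C(mt)^k,\qquad|\partial S|\leq C(mt)^{k-1}.
\]
Let $\Phi:X\to\R^k$ be a $1$-Lipschitz map with $\Phi(\psi(x))=tx$.

The chain maps $\alpha(\sigma):=\Phi_\#c(\sigma)$ and $\beta(\sigma):=t\sigma$ agree on vertices, and they send $j$-cubes to integral currents in $\R^k$ of mass at most $Ct^j$. Put $H:=0$ on vertices. Inductively, for a $j$-cube $\sigma$ with $1\leq j\leq k-1$, the current $\alpha(\sigma)-\beta(\sigma)-H(\partial\sigma)$ is a cycle of mass at most $Ct^j$. By the Federer--Fleming isoperimetric inequality it bounds a current $H(\sigma)$ of mass at most $Ct^{j+1}$. Finally, $\alpha(Q)-\beta(Q)-H(\partial Q)$ is a compactly supported $k$-cycle in $\R^k$ and so vanishes. The multiplicity $\theta$ of $\Phi_\#S$ therefore satisfies
\[
 \int|\theta-\chi_{tQ}|\leq Cm^{k-1}t^k .
\]
Fix $m\geq2C$. Then $\mathcal V(S,\Phi)\geq\frac12(mt)^k$, and letting $t\to\infty$ gives $(*_k)$.

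Now let $k=2$ and suppose $X$ is not Gromov hyperbolic. By \cite[Lemma 4.2]{W08} there are $\lambda,\delta>0$, numbers $r_n\to\infty$, Lipschitz loops $\gamma_n$ of length at most $\lambda r_n$, and $1$-Lipschitz maps $\Phi_n:X\to\R^2$, such that $\Phi_n\circ\gamma_n$ encloses signed area at least $\delta r_n^2$. Subdivide $\gamma_n$ into at most $\lambda r_n+1$ arcs of length at most one, and let $z_n\in C^1_1(X)$ be the resulting cycle. It bounds a chain $S_n\in C^s_2(X)$ with $|S_n|\leq Cr_n^2$.

Replacing $\Phi_n\circ\gamma_n$ by the polygon $\Phi_{n\#}z_n$ changes the signed area by $O(r_n)$. So for large $n$ the multiplicity $\theta_n$ of $\Phi_{n\#}S_n$ satisfies $\int|\theta_n|\geq\frac\delta2r_n^2$. The total variation of $\theta_n$ is $O(r_n)$, so $\int\theta_n^2\leq Cr_n^2$ by the Sobolev inequality. The Cauchy--Schwarz inequality now bounds $\mathcal V_n/r_n^2$ from below by a positive constant.
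\end{proof}

We next slice the chains over a lattice.

\begin{lem}\label{lem:slices}
Let $S\in C^s_k(X)$ and let $\Phi:X\to\R^k$ be $1$-Lipschitz. Then there are $0$-chains $T(y)$ and integers $m(y),b(y)\geq0$, indexed by $y\in\Z^k$, with the following properties.
\begin{enumerate}
\item $T(y)$ is a sum of at most $m(y)$ signed unit point masses. If $x$ and $x'$ are among the points of $T(y)$ and $T(y')$, respectively, then $d(x,x')\geq|y-y'|-2s$.
\item $\sum_ym(y)\leq(2s+3)^k|S|$ and $\sum_yb(y)\leq(2s+3)^k|\partial S|$.
\item If $b(y)=0$ then, for every $i$, the chains $T(y)$ and $T(y+e_i)$ have the same degree and
\[
 \|T(y+e_i)-T(y)\|\leq(k+1)s\,m(y).
\]
\item There are at least $\mathcal V(S,\Phi)$ points $y$ with $\deg T(y)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The average of $\#\{y\in\Z^k:\theta(y+t)\neq0\}$ over $t\in[0,1]^k$ equals $\mathcal V(S,\Phi)$. After translating $\Phi$ we may thus assume that $\theta(y)\neq0$ for at least this many $y\in\Z^k$. We may also assume that the vertices and edges of the lattice are in general position with respect to the images of the simplices of $S$ and of their faces.

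For a $k$-tuple of the chain, that is, a simplex $\sigma=(\sigma_0,\dots,\sigma_k)$, let $\epsilon_\sigma(y)\in\{0,\pm1\}$ be the multiplicity of $\Phi_\#\sigma$ at $y$. Define
\[
 T(y):=\sum_\sigma S(\sigma)\epsilon_\sigma(y)\,\delta_{\sigma_0},\qquad
 m(y):=\sum_{|\Phi(\sigma_0)-y|\leq s+1}|S(\sigma)| ,
\]
and define $b(y)$ in the same way as $m(y)$, with $\partial S$ in place of $S$. We have $\deg T(y)=\theta(y)$, and $\epsilon_\sigma(y)\neq0$ implies $|\Phi(\sigma_0)-y|\leq s$. This gives (1), (2) and (4).

Fix $y$ and $i$. For a $(k-1)$-simplex $\tau$ let $\eta_\tau\in\{0,\pm1\}$ be the intersection number of $\Phi_\#\tau$ with the segment $[y,y+e_i]$. With the appropriate sign convention,
\[
 \epsilon_\sigma(y+e_i)-\epsilon_\sigma(y)=\sum_\tau\partial\sigma(\tau)\,\eta_\tau .
\]
Consequently,
\[
 T(y+e_i)-T(y)=\sum_{\sigma,\tau}S(\sigma)\,\partial\sigma(\tau)\,\eta_\tau\,(\delta_{\sigma_0}-\delta_{\tau_0})
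 +\sum_\tau\partial S(\tau)\,\eta_\tau\,\delta_{\tau_0}.
\]
The last sum vanishes if $b(y)=0$. Only simplices $\sigma$ counted by $m(y)$ contribute to the first sum. Each has $k+1$ faces, and $d(\sigma_0,\tau_0)\leq s$. This proves (3).
\end{proof}

\section{Stationary pseudometrics}\label{sec:ergodic}

Let $\Z^k$ act ergodically on a probability space $(\Omega,\mu)$, preserving $\mu$. We write the action as $\omega\mapsto x\omega$. A \emph{stationary pseudometric} is a measurable family of pseudometrics $a_\omega$ on $\Z^k$ with $a_{z\omega}(x,y)=a_\omega(x+z,y+z)$.

If the increments $a_\omega(0,e_i)$ lie in the Lorentz space $L^{k,1}$ then $a_\omega(0,x)$ is almost surely asymptotic to a seminorm of $x$. This is the shape theorem of Boivin \cite{Boi} and Bj\"orklund \cite{Bjo}. We have only integrable increments, and use the following substitute. Its proof imitates the classical proof of approximate differentiability of Sobolev functions. For the ergodic theorems of Birkhoff, Kingman and Wiener we refer to \cite{Kre}.

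\begin{prop}\label{prop:shape}
Let $a$ be a stationary pseudometric for which $g(\omega):=\sum_ia_\omega(0,e_i)$ is integrable. Then there is a seminorm $\|\cdot\|$ on $\R^k$ such that:
\begin{enumerate}
\item For each $v\in\Z^k$ we have $a_\omega(0,nv)/n\to\|v\|$ almost everywhere.
\item For every $\varepsilon>0$ there are a set $E\subset\Omega$ with $\mu(E)>1-\varepsilon$ and a sublinear function $u$ such that
\[
 \big|a_\omega(x,y)-\|x-y\|\big|\leq u(|x-y|)\qquad\text{whenever }x\omega,\,y\omega\in E .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The formula $\|v\|:=\lim_n\frac1n\int a_\omega(0,nv)\,d\mu$ defines a symmetric, homogeneous and subadditive function on $\Z^k$. It extends to a seminorm on $\R^k$. By Kingman's theorem, $a_\omega(0,nv)/n$ converges almost everywhere and in $L^1$. For $z\in\Z^k$ we have
\[
 |a_{z\omega}(0,nv)-a_\omega(0,nv)|\leq a_\omega(0,z)+a_\omega(nv,nv+z),
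\]
and the integral of the right-hand side does not depend on $n$. The limit is therefore invariant under $\Z^k$, and (1) follows from ergodicity.

Let $g^*(\omega)$ be the supremum of the averages of $z\mapsto g(z\omega)$ over the cubes in $\Z^k$ centered at $0$. It is finite almost everywhere by Wiener's theorem. We claim that
\begin{equation}\label{eq:maximal}
 a_\omega(x,y)\leq C_k|x-y|\,\big(g^*(x\omega)+g^*(y\omega)\big).
\end{equation}
For finite sets $P,P'\subset\Z^k$ let $A(P,P')$ be the average of $a_\omega$ over $P\times P'$. This quantity satisfies the triangle inequality. Let $P$ be a cube with $n^k$ points, and join any two of its points by changing one coordinate after another. Each edge is used by at most $n^{k+1}$ ordered pairs. Hence $A(P,P)$ is at most $n$ times the average of $g(z\omega)$ over $z\in P$.

Let $P_j(x)$ be the cube with $3^{jk}$ points centered at $x$. If $P'\subset P_j(x)$ has $3^{(j-1)k}$ points, it follows that $A(P',P_j(x))\leq3^{k+j}g^*(x\omega)$. Choose the least $J\geq1$ with $3^{J-1}\geq|x-y|$. Then $P_{J-1}(y)\subset P_J(x)$. Summing along the sequence
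\[
 P_0(x),\dots,P_J(x),P_{J-1}(y),\dots,P_0(y)
\]
gives \eqref{eq:maximal}.

Choose $\lambda$ such that $E_0:=\{g^*\leq\lambda\}$ has measure greater than $1-\varepsilon$. For $\omega\in E_0$ and $R\geq1$ put
\[
 \Delta_R(\omega):=\sup\Big\{\frac{|a_\omega(0,x)-\|x\||}{|x|}:\ |x|\geq R,\ x\omega\in E_0\Big\},
\]
with $\sup\emptyset=0$. By \eqref{eq:maximal} these functions are uniformly bounded. We show that $\Delta_R\to0$ almost everywhere on $E_0$.

For almost every $\omega\in E_0$, statement (1) holds for all $v$. By Birkhoff's theorem we may also assume that, for each $v\neq0$, the set $N_v:=\{n\in\N:(nv)\omega\in E_0\}$ has positive density. The ratios of consecutive elements of $N_v$ then tend to one. Fix such an $\omega$, and let $|x_j|\to\infty$ with $x_j\omega\in E_0$. After passing to a subsequence, $x_j/|x_j|$ converges. Given $\eta>0$ we can thus find $v\in\Z^k\setminus\{0\}$ and $n_j\in N_v$ with $|x_j-n_jv|\leq\eta|x_j|$ for all large $j$. By \eqref{eq:maximal},
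\[
 |a_\omega(0,x_j)-a_\omega(0,n_jv)|\leq2C_k\lambda\eta|x_j| .
\]
Together with (1) this bounds $\limsup_j|a_\omega(0,x_j)-\|x_j\||/|x_j|$ by a fixed multiple of $\eta$. Since $\eta$ was arbitrary, $\Delta_R(\omega)\to0$.

By Egorov's theorem the convergence is uniform on some $E\subset E_0$ with $\mu(E)>1-\varepsilon$. Put $u(t):=\sup_{1\leq R\leq t}\sup_ER\Delta_R$ for $t\geq1$, and $u(t):=0$ for $t<1$. This function is sublinear, and (2) follows because $a_\omega(x,y)=a_{x\omega}(0,y-x)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The heart of the proof is the following statement, in which no isoperimetric inequality is assumed.

\begin{thm}\label{thm:criterion}
A proper cocompact metric space which satisfies $(*_k)$ contains a $k$-dimensional almost-flat.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:slices} to the pairs $(S_n,\Phi_n)$ to obtain $T_n$, $m_n$ and $b_n$. Let
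\[
 D_n:=\{y\in\Z^k:\deg T_n(y)\neq0\}.
\]
This is a finite set with at least $\mathcal V_n$ elements. By $(*_k)$ and part (2) of the lemma, the averages of $m_n$ over $D_n$ are bounded, and the number of $y\in\Z^k$ with $b_n(y)>0$ is $o(\#D_n)$. If exactly one of $y$ and $y+e_i$ belongs to $D_n$ then $b_n(y)>0$, by part (3). Thus $(D_n)$ is a F\o lner sequence in $\Z^k$.

\smallskip
{\it The limit measure.}
Let $I:=\Z^k\times\{1,2,\dots\}$. A \emph{configuration} consists of four functions
\[
 m:\Z^k\to\{0,1,\dots,\infty\},\qquad b:\Z^k\to\{0,1\},
\]
\[
 e:I\to\{0,\pm1\},\qquad d:I\times I\to[0,\infty].
\]
With the product topology, the configurations form a compact metrizable space $\Omega_0$, on which $\Z^k$ acts by shifts. An index $p=(v,i)$ with $e(p)\neq0$ is called an \emph{atom over $v$}.

For each $n$ and $y$ fix a presentation
\[
 T_n(y)=\sum_{i\geq1}e_n(y,i)\,\delta_{x_n(y,i)}
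\]
as in part (1) of Lemma~\ref{lem:slices}, with $e_n(y,i)=0$ for $i>m_n(y)$. Choose $x_n(y,i)$ arbitrarily when $e_n(y,i)=0$. Define $\omega_{n,y}\in\Omega_0$ by
\[
 m(v)=m_n(y+v),\qquad b(v)=\min\{b_n(y+v),1\},\qquad e(v,i)=e_n(y+v,i),
\]
\[
 d((v,i),(w,j))=d_X\big(x_n(y+v,i),x_n(y+w,j)\big).
\]
Let $\mu_n$ be the law of $\omega_{n,y}$ for $y$ uniformly distributed in $D_n$, and let $\mu_0$ be a weak limit of a subsequence. By the F\o lner property $\mu_0$ is invariant. We have $\int m(0)\,d\mu_0<\infty$ by lower semicontinuity, and $b(0)=0$ almost surely. Hence, almost surely, $m(v)<\infty$ and $b(v)=0$ for all $v$.

Almost every configuration is a limit of configurations $\omega_{n,y_n}$ with $y_n\in D_n$. Along such a sequence each finite value $m(v)$, each $b(v)$ and each $e(p)$ is eventually constant. Write $T(v):=\sum_ie(v,i)\delta_{(v,i)}$. Then the following hold almost surely.
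\begin{enumerate}
\item[(a)] $d$ is a pseudometric on $I$, possibly taking the value $\infty$. There are at most $m(v)$ atoms over $v$. Atoms over $v$ and $w$ are at distance at least $|v-w|-2s$.
\item[(b)] $\deg T(0)\neq0$.
\item[(c)] The positive and the negative unit masses of $T(v+e_i)-T(v)$ can be paired with total distance at most $(k+1)s\,m(v)$.
\end{enumerate}
For (c) note that there are only finitely many possible pairings, so one of them works along a subsequence.

\smallskip
{\it Clusters.}
Call an equivalence class of atoms under the relation $d<\infty$ a \emph{cluster}. For a cluster $\Gamma$ let $T_\Gamma(v)$ be the part of $T(v)$ which lies in $\Gamma$. The pairing in (c) matches atoms of the same cluster only. Therefore $\deg\Gamma:=\deg T_\Gamma(v)$ does not depend on $v$, and
\begin{equation}\label{eq:clusters}
 \sum_\Gamma\|T_\Gamma(e_i)-T_\Gamma(0)\|\leq(k+1)s\,m(0).
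\end{equation}
A cluster of non-zero degree has atoms over every $v$. By (a) and (b), the number of such clusters is between $1$ and $m(0)$.

Let $\Omega$ be the set of pairs $(\omega,\Gamma)$, where $\omega$ is a configuration with the above properties and $\Gamma$ is a cluster of non-zero degree. Labeling $\Gamma$ by its first atom over $0$ identifies $\Omega$ with a Borel subset of $\Omega_0\times\N$. Endow it with the product of $\mu_0$ and counting measure. This measure is finite and non-zero. It is invariant under $\Z^k$, because a shift maps the clusters of non-zero degree of a configuration bijectively onto those of the shifted one.

For $(\omega,\Gamma)\in\Omega$ define
\[
 a(v,w):=\frac{\|T_\Gamma(w)-T_\Gamma(v)\|}{|\deg\Gamma|}.
\]
This is a stationary pseudometric, and its increments are integrable by \eqref{eq:clusters}. By the ergodic decomposition there is an ergodic invariant probability measure $\mu$ on $\Omega$ for which the increments are still integrable and which is carried by pairs with $\omega\in\spt\mu_0$.

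Let $p(v)$ be the first atom of $\Gamma$ over $v$. Let $\rho(v)<\infty$ be the sum of the distances from $p(v)$ to the atoms of $\Gamma$ over $v$. Then $\|T_\Gamma(v)-(\deg\Gamma)\delta_{p(v)}\|\leq\rho(v)$. Since $|\deg\Gamma|\geq1$, we obtain
\begin{equation}\label{eq:points}
 \big|a(v,w)-d(p(v),p(w))\big|\leq\rho(v)+\rho(w).
\end{equation}

\smallskip
{\it The almost-flat.}
Let $\|\cdot\|$ be the seminorm given by Proposition~\ref{prop:shape}. By (a) and \eqref{eq:points},
\[
 a(0,nv)\geq n|v|-2s-\rho(0)-\rho(nv).
\]
The distribution of $\rho(nv)$ does not depend on $n$, so $\rho(nv)/n\to0$ in measure. It follows that $\|v\|\geq|v|$, so $\|\cdot\|$ is a norm.

By Proposition~\ref{prop:shape} there are sets $E_j\subset\Omega$ with $\mu(E_j)>1-2^{-j}$ on which its conclusion (2) holds and on which $\rho(0)$ is bounded. Put $E_j':=\bigcap_{i\geq j}E_i$. By Wiener's ergodic theorem we can choose one point $(\omega,\Gamma)$ such that, for every $j$, the set
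\[
 \Lambda_j:=\{v\in\Z^k:v(\omega,\Gamma)\in E_j'\}
\]
has density $\mu(E_j')$. These sets increase and their densities tend to $1$. By \eqref{eq:points} there are sublinear functions $u_j$ with
\[
 \big|d(p(v),p(w))-\|v-w\|\big|\leq u_j(|v-w|)\qquad\text{for }v,w\in\Lambda_j .
\]

It remains to realize the points $p(v)$ in $X$. Since $\omega\in\spt\mu_0$, it is a limit of configurations $\omega_{n,y_n}$. So there are maps $f_n:\Z^k\to X$ with
\[
 d_X(f_n(v),f_n(w))\to d(p(v),p(w))<\infty\qquad\text{for all }v,w .
\]
After composing with isometries, the points $f_n(0)$ stay in a compact set. As $X$ is proper, a subsequence of $(f_n)$ converges pointwise. Its limit is an almost-flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
That (1) implies (2) follows from Proposition~\ref{prop:chains} and Theorem~\ref{thm:criterion}.

Assume (2), and let $f$, $\Lambda_j$, $u_j$ be as in Definition~\ref{def:flat}. If a ball of radius $\eta|x|$ about $x$ misses $\Lambda_j$, where $0<\eta<1$ and $|x|$ is large, then the complement of $\Lambda_j$ fills a proportion at least $c_k\eta^k$ of the cube $[-2|x|,2|x|]^k$. So there are $\eta_j\to0$ and an increasing sequence $R_j\to\infty$ such that
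\[
 \dist(x,\Lambda_j)\leq\eta_j|x|\quad\text{and}\quad u_j(4|x|)\leq|x|/j\qquad\text{whenever }|x|\geq R_j .
\]
For $R_j\leq|x|<R_{j+1}$ let $x'$ be a point of $\Lambda_j$ nearest to $x$, and put $F(x):=f(x')$. For $|x|<R_1$ use $\Lambda_1$. Then $|x-x'|=o(|x|)$. If $|y|\leq|x|$ and $R_j\leq|x|<R_{j+1}$ then both $x'$ and $y'$ lie in $\Lambda_j$, and $|x'-y'|\leq4|x|$ when $j$ is large. This proves (3), with $V=(\R^k,\|\cdot\|)$.

Assume (3). By cocompactness, every asymptotic cone of $X$ is isometric to an ultralimit of spaces $(X,r_n^{-1}d)$ based at $F(0)$. The map $x\mapsto(F(r_nx))_n$ embeds $V$ isometrically in it. Hence (4) holds, and (4) clearly implies (1).

Let $k=2$. If $X$ is not Gromov hyperbolic then (2) holds, by Proposition~\ref{prop:chains} and Theorem~\ref{thm:criterion}. If $X$ is Gromov hyperbolic then its asymptotic cones are trees, so (4) fails.
\end{proof}

Theorem~\ref{thm:groups} follows by applying Theorem~\ref{thm:main} to the Cayley graph of $G$ and moving each point $f(x)$ to a nearest vertex. Note that the implications from (2) to (3) and (4) use no isoperimetric inequality.

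\section{The sharp constant for the filling radius inequality}\label{sec:radius}

Let $\gamma$ be a Lipschitz loop in $X$, and let $Y$ contain $X$ isometrically. The filling radius $\fillrad_Y(\gamma)$ is the infimum of all $r$ such that $\gamma$ is null-homologous in the $r$-neighborhood of its image in $Y$. We use singular homology. In \cite{W08} integral currents are used instead, and the lower bounds below hold for either definition. The filling area $\fillarea_Y(\gamma)$ is the infimum of the masses of the integral currents in $Y$, in the sense of \cite{AK}, with boundary $\gamma$. As usual, $X$ is regarded as a subset of $L^\infty(X)$.

We recall the following from \cite{W08}. A space is \emph{admissible} if it lies at finite Hausdorff distance in a complete space in which every Lipschitz loop has filling area at most a constant times its squared length. An admissible geodesic space which is not Gromov hyperbolic has asymptotic rank at least two \cite[Proposition 4.1]{W08}. The constant $\alpha_0$ is the largest number such that every normed plane $V$ contains a loop of length one with filling radius at least $\alpha_0$ in $L^\infty(V)$. One has $\alpha_0\leq\frac18$, by \cite[Section 6]{W08}.

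The area estimate in the next lemma is the last step of the proof of \cite[Theorem 5.1]{W08}. The estimate for the radius comes from Auerbach's lemma.

\begin{lem}\label{lem:loops}
Let $V$ be a normed plane and $\eta>0$. There are a finite set $A\subset V$ and $\delta>0$ with the following property. If $X$ is geodesic and there is a $(1+\delta)$-biLipschitz map $\psi:(A,L\|\cdot\|)\to X$, then $X$ contains loops $\gamma,\gamma'$ as in Corollary~\ref{cor:scales}.
\end{lem}

\begin{proof}
Choose functionals $\xi_1,\xi_2\in V^*$ of norm one which maximize $|\xi_1\wedge\xi_2|$. The map $\xi=(\xi_1,\xi_2):V\to\R^2$ is $1$-Lipschitz. The dual basis $v_1,v_2$ consists of unit vectors, because
\[
 \|v_1\|=\max_{\|\zeta\|=1}|\zeta(v_1)|=\max_{\|\zeta\|=1}\frac{|\zeta\wedge\xi_2|}{|\xi_1\wedge\xi_2|}=1,
\]
and likewise for $v_2$. So the parallelogram $\xi^{-1}([-1,1]^2)$ has perimeter $8$.

Fix a small $\tau>0$, and let $P\subset V$ be a convex body of perimeter $1-\tau$. Choose a finite set dividing $\partial P$ into arcs of length at most $\tau$, and suppose it is contained in $A$. Joining the images of consecutive points under $\psi$ by geodesics gives a loop $c$ in $X$. Its length is at most $L$ if $\delta\leq\tau$. Extend $\psi(x)\mapsto L\xi(x)$ to a $(1+\delta)$-Lipschitz map $\Phi:L^\infty(X)\to\R^2$. Suitably parametrized, the loops $\Phi\circ c$ and $L\xi(\partial P)$ are at uniform distance at most $3\tau L$, and both have length at most $2L$.

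First take $P:=\frac{1-\tau}8\,\xi^{-1}([-1,1]^2)$. Then $\Phi\circ c$ winds once around the origin and stays at distance at least $r_0:=(\frac{1-\tau}8-3\tau)L$ from it. If $(1+\delta)r<r_0$ then $\Phi$ maps the $r$-neighborhood of $c$ into $\R^2\setminus\{0\}$, so $c$ does not bound in this neighborhood. Thus $\fillrad_{L^\infty(X)}(c)\geq r_0/(1+\delta)$.

Next, $\mathcal L^2(\xi(P))$ is by definition the mass$*$ area of $P$. By \cite[Section 2.4]{W08} we can choose $P$ so that this area is at least $(1-\tau)^2/4\pi$. The signed area enclosed by $\Phi\circ c$ is then at least $(\frac1{4\pi}-C\tau)L^2$ in absolute value, with $C$ universal. For every integral current with boundary $c$, this signed area is at most $(1+\delta)^2$ times the mass.

Let $A$ be the union of the two finite sets used, and choose $\tau$ and $\delta$ small enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scales}]
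Let $F:V\to X$ be as in Theorem~\ref{thm:main}(3). For every sufficiently large $L$, Lemma~\ref{lem:loops} applies to $\psi(x):=F(Lx)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Applying Lemma~\ref{lem:loops} with $X=V$ gives $\alpha_0\geq\frac18$, and hence $\alpha_0=\frac18$. Suppose $X$ is admissible and not Gromov hyperbolic. By Lemmas~\ref{lem:kirchheim} and~\ref{lem:loops} there are, for each $\eta>0$ and for arbitrarily large $L$, loops of length at most $L$ with filling radius at least $(\frac18-\eta)L$ in $L^\infty(X)$. Their lengths tend to infinity with $L$. This proves (1).

We turn to (2). Let $\gamma:\R/\ell\Z\to X$ be a long loop parametrized by arc-length, and put $r:=0.1005\,\ell$. By hypothesis, $\gamma$ is null-homologous in the open $r$-neighborhood $U$ of its image. We claim that there are $p\in X$ and parameters $t_1,t_2,t_3$, not contained in an open half-circle, with $d(p,\gamma(t_i))\leq r$.

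Suppose not. By Carath\'eodory's theorem, for each $p\in U$ the set
\[
 \{e^{2\pi it/\ell}:d(p,\gamma(t))\leq r\}
\]
then lies in an open half-plane whose boundary passes through $0$. Hence
\[
 z(p):=\int_0^\ell\max\{r-d(p,\gamma(t)),0\}\,e^{2\pi it/\ell}\,dt
\]
defines a continuous map $U\to\mathbb C\setminus\{0\}$. Moreover, $z(\gamma(t))$ and $e^{2\pi it/\ell}$ lie in a common such half-plane. So $z\circ\gamma$ has winding number one, which is impossible. This proves the claim.

The parameters $t_i$ divide $\gamma$ into arcs of lengths $\lambda_1\ell\geq\lambda_2\ell\geq\lambda_3\ell$, where $\lambda_1\leq\frac12$. Join $p$ to the points $\gamma(t_i)$ by geodesics. If $\lambda_1\geq0.42$, use the two geodesics which end at the endpoints of the longest arc. They split $\gamma$ into two loops whose squared lengths add up to at most
\[
 \big((\lambda_1+0.201)^2+(1.201-\lambda_1)^2\big)\ell^2\leq0.996\,\ell^2 .
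\]
If $\lambda_1<0.42$, use all three geodesics. They split $\gamma$ into three loops whose squared lengths add up to at most
\[
 \sum_i(\lambda_i+0.201)^2\ell^2\leq(0.42+0.402+0.122)\,\ell^2\leq0.996\,\ell^2 .
\]

Let $\kappa$ be the upper limit of $\fillarea_{L^\infty(X)}(\gamma)/\length(\gamma)^2$ as the length tends to infinity. It is finite by the cone inequality in Banach spaces. For each $\kappa'>\kappa$ there is a constant $K$ such that every loop satisfies $\fillarea_{L^\infty(X)}\leq\kappa'\length^2+K$. Since filling area is subadditive, the splitting above gives $\kappa\leq0.996\,\kappa'$. Hence $\kappa=0$. A geodesic space with $\kappa=0$ is Gromov hyperbolic by \cite[Theorem 5.4]{W08}.
\end{proof}

\end{document}
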